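\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{cnj}[dfn]{Conjecture}
\newtheorem{lm}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{thml}{Theorem}

\newcommand{\e}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\sech}{sech}

\title{Scalar curvature, volume and Stoker's conjecture\\ for hyperbolic polytopes in all dimensions}
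\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K\subset\HH^n$, $n\ge3$, be a compact convex polytope. Consider a Riemannian polytope of the same combinatorial type with scalar curvature at least $-n(n-1)$, mean convex facets, and dihedral angles no larger than those of $K$. We prove that its volume is at least the volume of $K$, with equality only if it is isometric to $K$. The polytope need not be simple and its angles may be obtuse.

We deduce the hyperbolic Stoker conjecture in every dimension $n\geq 3$: a compact convex polytope in $\HH^n$ is determined up to isometry by its combinatorics and its dihedral angles.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

The boundary of a convex polyhedron carries two natural kinds of data, the induced metric and the dihedral angles. For a large class of hyperbolic 3-manifolds with polyhedral boundary, Prosanov~\cite{Pro} proved that the induced metric determines the manifold. The conjectures of Thurston on convex cores, towards which that work made progress, have since been proved by Dular--Schlenker~\cite{DS1,DS2}. The infinitesimal step in~\cite{Pro} rests on a theorem about the second kind of data, namely the local rigidity of hyperbolic cone-manifolds with respect to their angles~\cite{Wei2}. The corresponding global question is much older. Its basic case goes back to Stoker~\cite{Sto}.

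\begin{cnj}[Stoker, hyperbolic version]
\label{stoker}
Two compact convex polytopes in $\HH^n$, $n\ge3$, with the same combinatorics and the same dihedral angles are congruent.
\end{cnj}

In dimension 3 this was proved by Andreev~\cite{And} for non-obtuse angles and by Rivin--Hodgson~\cite{RH} for simple polyhedra. For general polyhedra, the works of Mazzeo--Montcouquiol~\cite{MM}, Montcouquiol~\cite{Mon} and Weiss~\cite{Wei2} give

\begin{thm}
Compact convex polyhedra in $\HH^3$ of a fixed combinatorial type are locally parametrized by their dihedral angles.
\end{thm}

The usual way from local to global rigidity is to deform the angles to a range where uniqueness is known. For obtuse angles the combinatorics can degenerate along the way. In dimensions $n\ge4$ the angles cannot in general be varied independently at all.

We take a different route and characterize a hyperbolic polytope as the unique solution of a minimization problem that depends only on its combinatorics and angles. The model is Schoen's conjecture~\cite{Schoen} that a closed hyperbolic manifold has the least volume among metrics of scalar curvature at least $-n(n-1)$.

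\subsection{Our results}

Throughout the paper $n\ge3$, and polytopes are compact, convex and have non-empty interior. Faces of codimension one and two are called \emph{facets} and \emph{ridges}.

\begin{dfn}
A \emph{Riemannian polytope} $(P,g)$ is a polytope $P\subset\R^n$ together with a smooth Riemannian metric $g$ defined in a neighborhood of $P$.
\end{dfn}

By the Klein model, every polytope in $\HH^n$ is a Riemannian polytope.

\begin{dfn}
Let $K\subset\HH^n$ be a polytope and $(P,g)$ be a Riemannian polytope. Fix an isomorphism of their face lattices, and denote corresponding facets by $K_i$ and $P_i$. We say that $(P,g)$ \emph{dominates} $K$ if

(1) every facet of $P$ has mean curvature $H\ge0$;

(2) at every point of every ridge of $P$ the interior dihedral angle is at most the interior dihedral angle of $K$ at the corresponding ridge.
\end{dfn}

Here $H$ is the sum of the principal curvatures, with the sign that makes it positive for a ball. We write $\scal_-=\max(-\scal,0)$. Our main result is

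\begin{thml}
\label{main1}
If $(P,g)$ dominates $K\subset\HH^n$, then
\begin{equation}
\label{mainineq}
\vol(K)\le\int_P\left(\frac{\scal_-}{n(n-1)}\right)^{n/2}d\vol_g .
\end{equation}
In particular, if $\scal\ge-n(n-1)$, then $\vol(P,g)\ge\vol(K)$. In this case the volumes are equal if and only if there is an isometry $(P,g)\to K$ taking each $P_i$ to $K_i$.
\end{thml}

Applying it to two hyperbolic polytopes, we obtain

\begin{thml}
\label{main2}
Conjecture~\ref{stoker} holds for every $n\ge3$. More generally, let $K,K'\subset\HH^n$ be combinatorially equivalent polytopes such that each dihedral angle of $K'$ is at most the corresponding angle of $K$. Then either $\vol(K')>\vol(K)$, or the combinatorial equivalence is induced by an isometry of $\HH^n$.
\end{thml}

Let us describe the proof. Attaching to each face of $K$ its product with its Euclidean normal cone, we get a CAT(0) space. The normal to $K_i$ is a point at infinity of this space. Let $b_i$ be its Busemann function. For maps $f:P\to K$ we consider the energy
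\begin{equation}
\label{energy}
\cE(f)=\int_P\|df\|+\sum_i\int_{P_i}b_i\circ f,
\end{equation}
where $\|df\|$ is the sum of the singular values of $df$. We do not require $f$ to take faces to faces. The dihedral angles enter only through the angles between the gradients of the functions $b_i$, and this is why obtuse angles cause no difficulty.

Denote by $\sigma_2(df)$ the second elementary symmetric function of the singular values. The main step is

\begin{prop}
\label{cover}
If $(P,g)$ dominates $K$, then some minimizing sequence for $\cE$ converges in $L^1$ to a map $f:P\to K$ of bounded variation with the following property. Almost every $q\in K$ has a preimage $x$ at which $f$ has an invertible approximate differential and
$$\sigma_2(df_x)\le-\tfrac12\scal(x).$$
\end{prop}

Inequality~\eqref{mainineq} then follows from the area formula. To find the point $x$ we solve a Dirac equation on $P$ with a large potential vanishing on $f^{-1}(q)$. The solution is used as a test function for the contraction of $f$ towards $q$. The leading terms of the Lichnerowicz formula and of the first variation of $\cE$ cancel, and the remaining terms compare the curvatures of $g$ and of $\HH^n$. No regularity theory for minimizers of $\cE$ is needed. The most delicate point, treated in Section~\ref{scalesec}, is that for almost every $q$ the solution cannot concentrate on the singularities of $f$.

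\subsection{Related work}

Rivin~\cite{Riv} proved that ideal polyhedra in $\HH^3$ are determined by their angles. Belletti~\cite{Bel} showed that Conjecture~\ref{stoker} for $n=3$ would follow from a volume conjecture for quantum invariants of graphs. Schlenker~\cite{Sch} showed that the spherical analogue is false. For the infinitesimal problem see also the recent work of Winter~\cite{Win}. The theorem of Rivin--Hodgson was extended to 3-manifolds with boundary in~\cite{Pro2}.

The double of a polyhedron is a cone-manifold. Global rigidity of hyperbolic cone-3-manifolds with cone angles at most $\pi$ is due to Kojima~\cite{Koj} and Weiss~\cite{Wei1}. Yoshida~\cite{Yos} showed that the deformations they use can degenerate for larger angles. We do not treat general cone-manifolds here.

The Euclidean counterpart of Theorem~\ref{main1} is Gromov's dihedral rigidity conjecture~\cite{Gro}. It was treated by Dirac operator methods by Wang--Xie--Yu~\cite{WXY,WXY2}, by Brendle~\cite{Bre} under a matching angle hypothesis, and by Bi~\cite{Bi}. Wang--Xie~\cite{WX} applied these methods to the Euclidean Stoker conjecture. The boundary value problem in Section~\ref{diracsec} and the idea of rounding the corners come from these works. Dihedral rigidity is also known for certain hyperbolic models with horospherical faces~\cite{Li}. For polytopes with totally geodesic faces some condition such as equality of volumes is necessary, since a regular simplex is dominated by every larger regular simplex.

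For closed manifolds, Schoen's volume inequality in dimension 3 follows from Perelman's work, see~\cite{AST}. Under a Ricci curvature bound it is due to Besson--Courtois--Gallot~\cite{BCG} in all dimensions.

Several other ingredients are borrowed. The integral of $\|df\|$ was studied for maps of surfaces to hyperbolic 3-manifolds by Bonsante--Mondello--Schlenker~\cite{BMS}. Localization by a large potential is due to Witten~\cite{Wit}, and its use for scalar curvature is developed, for example, in~\cite{CZ}. Our CAT(0) space is a level set of the cosmological time of a flat spacetime, as in~\cite{Bon}. In Section~\ref{scalesec} we use Serre's compensated integrability~\cite{Ser1,Ser2}.

\section{Preliminaries}

\subsection{Notation and quoted results}

For a linear map $A$ between Euclidean spaces, $\|A\|$ is the trace norm, $|A|$ is the Hilbert--Schmidt norm, and $\la A,B\ra=\tr(AB^T)$. Note that $\|v\otimes w\|=|v||w|$. We write $|v\wedge w|$ for the area of the parallelogram spanned by $v$ and $w$, and $\log_q$ for the inverse of $\exp_q$ in $\HH^n$. Function spaces of maps to $K$ are defined through the Klein model. Integrals are taken with respect to the Riemannian volume or area.

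\begin{thm}[Ekeland~\cite{Eke}]
\label{ekeland}
Let $\cE$ be continuous and bounded below on a complete metric space. For every $\e>0$ there is $f$ such that $\cE(f)\le\inf\cE+\e$ and $\cE(u)\ge\cE(f)-\e\dist(u,f)$ for all $u$.
\end{thm}

\begin{thm}[Serre~\cite{Ser1,Ser2}]
\label{serre}
Let $A$ be a compactly supported integrable field of positive semidefinite symmetric matrices on $\R^n$, whose row-wise divergence is a finite measure. Then
$$\int(\det A)^{\frac1{n-1}}\le C_n\big(|\dv A|(\R^n)\big)^{\frac n{n-1}}.$$
\end{thm}

We also use two standard facts on a map $f$ of bounded variation, see~\cite{AFP}. First, at almost every $x$ it is \emph{$L^1$-differentiable}: there is a linear map $df_x$ such that the mean of $|f(y)-f(x)-df_x(y-x)|$ over $B(x,r)$ is $o(r)$. Second, almost all of the domain is covered by countably many compact sets on which $f$ is Lipschitz.

\subsection{Busemann functions of a polytope}

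We use the hyperboloid model $\HH^n\subset\R^{n,1}$. Let $\xi_i\in\R^{n,1}$ be the outer unit normal of $K_i$. For a face $F$ of $K$ let $C_F$ be the cone spanned by those $\xi_i$ for which $F\subset K_i$. In particular, $C_K=\{0\}$. For a proper face $F$, the unit vectors of $C_F$ form a convex spherical polytope $F^*$ contained in an open hemisphere. If $F=K_i\cap K_j$ is a ridge, then $F^*$ is an arc whose length $\theta_{ij}$ is the exterior dihedral angle. Put
$$K^*=\bigcup_F F^*,\qquad \widehat K=\bigcup_F(F+C_F)\subset\R^{n,1}.$$
Since $C_F$ is orthogonal to $F$, the induced metric on $F+C_F$ is the product metric. We give $\widehat K$ the resulting length metric.

\begin{lm}
\label{cat}
The space $\widehat K$ is complete and CAT(0), and $K$ is convex in it. For $x\in F$ and $\xi\in F^*$ the curve $t\mapsto x+t\xi$ is a geodesic ray. Two such rays are asymptotic if and only if they have the same $\xi$.
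\end{lm}

\begin{proof}
The set $\{z:\la z,y\ra\le-1\text{ for all }y\in K\}$ is the epigraph of a convex function on $\R^n$. Since $K$ is compact, this function has Lipschitz constant less than 1. A point $z$ lies on its graph exactly when the maximum of $\la z,\cdot\ra$ over $K$ equals $-1$. The maximum is then attained at a single point $x$, because $-\la z,\cdot\ra$ is strictly convex on $\HH^n$ where it is positive. The condition for a maximum says that $z-x$ lies in the normal cone at $x$. Conversely, every such $z$ lies on the graph. Thus the graph is $\widehat K$, and it is $C^1$ because its supporting hyperplanes are unique.

Mollifying the function, we get smooth convex graphs that are uniformly spacelike. They are complete, and non-positively curved by the Gauss equation. Their metrics are uniformly bi-Lipschitz to the Euclidean one and converge locally uniformly to the metric of $\widehat K$. Hence $\widehat K$ is complete, CAT(0), and bi-Lipschitz to $\R^n$ by the projection.

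By the product structure, the maps $x+v\mapsto x$ and $x+v\mapsto|v|$ are 1-Lipschitz. The first shows that $K$ is convex, and the second that our curves are rays. The last claim follows from the bi-Lipschitz property.
\end{proof}

We regard $\xi\in K^*$ as a point at infinity of $\widehat K$. Its Busemann function $b_\xi(y)=\lim_{t\to\infty}(\dist(y,x+t\xi)-t)$ is convex and 1-Lipschitz~\cite{BH}. It is non-negative on $K$ and vanishes on $F$ if $\xi\in F^*$. We put $b_i=b_{\xi_i}$.

For $q\in\inter K$ let $N_q(\xi)\in T_q\HH^n$ be the unit initial vector of the ray from $q$ to $\xi$. If $p$ is a further point on this ray, then $b_\xi\le b_\xi(p)+\dist(\cdot,p)$, with equality at $q$. So the convex function $b_\xi$ is differentiable at $q$ with gradient $-N_q(\xi)$, and
\begin{equation}
\label{grad}
b_\xi(y)\ge b_\xi(q)-\la\log_qy,N_q(\xi)\ra\qquad\text{for all }y\in K.
\end{equation}

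\begin{lm}
\label{bus}
For each $q\in\inter K$ there is $\kappa>0$ with the following properties. Let $y\in K$, $v=\log_qy$ and $N=N_q(\xi_i)$.

(1) The map $N_q$ is 1-Lipschitz from each $F^*$ to the unit sphere. If $y\in F$ and $\xi\in F^*$, then $\la v,N_q(\xi)\ra\ge0$.

(2) We have $b_i(y)-b_i(q)+\la v,N\ra\ge\kappa|v\wedge N|^2$.

(3) If $\la v,N\ra\le0$, then the ray from $y$ to $\xi_i$ passes within distance $|v\wedge N|$ of $q$.
\end{lm}

\begin{proof}
(1) For $x\in F$ and $\xi,\xi'\in F^*$ we have $\dist(x+t\xi,x+t\xi')\le t|\xi-\xi'|$. Angle comparison at $q$ gives the first claim as $t\to\infty$. The second follows from~\eqref{grad}, since $b_\xi(y)=0\le b_\xi(q)$.

(2) Denote the left-hand side by $\beta(v)$. Take $p=\exp_q(rN)\in\inter K$ with $r>0$. By~\eqref{grad} at $p$,
$$\beta(v)\ge-r-\la\log_p\exp_qv,N_p(\xi_i)\ra+\la v,N\ra.$$
The right-hand side is smooth, is invariant under rotations about $N$, and vanishes on $\R N$. For $v\perp N$ it equals
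$$\frac12\Big(\coth r-\frac r{\sinh^2r}\Big)|v|^2+O(|v|^4),$$
and the coefficient is positive. This proves (2) for small $v$. The function $\beta$ is convex along rays from $0$ and $\beta(0)=0$. Hence $\beta(v)\ge\beta(tv)/t$ for $0<t<1$, which gives (2) for all $y\in K$ with a smaller $\kappa$.

(3) Let $z$ lie on the ray from $q$ to $\xi_i$. The Euclidean comparison triangle of $yqz$ has angle at least $\angle(v,N)\ge\pi/2$ at $q$. Therefore $\dist(q,[y,z])\le|v|\sin\angle(v,N)$. Now let $z\to\xi_i$.
\end{proof}

\section{The Dirac equation on a Riemannian polytope}
\label{diracsec}

From now on $(P,g)$ dominates $K$. We use the same letter for corresponding faces of $P$ and $K$, except for facets. In this section we fix $q\in\inter K$. We identify $TP$ with $P\times\R^n$ by a smooth positively oriented orthonormal frame $(e_a)$. We identify $T_q\HH^n$ with $\R^n$ by a linear isometry, whose orientation is chosen below. The outer unit normal of a domain is denoted by $\nu$.

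\subsection{Domains with smooth boundary}

On $\Lambda^*\R^n$ consider the operators $c(v)=v\wedge{}-\iota_v$ and $\hat c(w)=w\wedge{}+\iota_w$. The first is skew-symmetric with square $-|v|^2$, the second is symmetric with square $|w|^2$, and they anticommute. On the trivial bundle with fiber $\Lambda^*\R^n$ take the spin connection and its Dirac operator,
$$\nabla=d+\frac14\sum_{a,b}\la\nabla e_a,e_b\ra c(e_a)c(e_b),\qquad\cD=\sum_ac(e_a)\nabla_{e_a}.$$
Then $\cD^2=\nabla^*\nabla+\frac14\scal$, and $\hat c(w)$ is parallel for constant $w$.

\begin{lm}
\label{smooth}
Let $\Omega\subset P$ be a smooth Euclidean-convex domain, $N:\pt\Omega\to S^{n-1}$ be a smooth map of degree one, and $W:\Omega\to\R^n$ be bounded and measurable. There is a non-zero $\phi\in H^1(\Omega;\Lambda^*\R^n)$ such that
\begin{equation}
\label{bvp}
\cD\phi+\hat c(W)\phi=0\ \text{ in the interior},\qquad\hat c(N)c(\nu)\phi=\phi\ \text{ on the boundary}.
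\end{equation}
It satisfies
$$\int_\Omega\Big(|\nabla\phi|^2+\frac{\scal}4|\phi|^2\Big)\le\int_\Omega|W|^2|\phi|^2+\frac12\int_{\pt\Omega}(\|dN\|-H)|\phi|^2.$$
\end{lm}

\begin{proof}
The symmetric involution $\chi=\hat c(N)c(\nu)$ preserves parity and anticommutes with $c(\nu)c(\tau)$ for all tangent vectors $\tau$. So it defines an elliptic local boundary condition, and $\cD+\hat c(W)$ is Fredholm from even $H^1$-sections satisfying this condition to odd $L^2$-sections~\cite{BB}. The index is unchanged by terms of order zero and by homotopies of $N$. By Hopf's theorem $N$ is homotopic to $\nu$. For $N=\nu$ we get, up to terms of order zero, the operator $d+d^*$ with the absolute boundary condition $\iota_\nu\phi=0$. Its index is the Euler characteristic of $\Omega$, which is 1. So a solution exists.

Let $\tau_a$ be orthonormal principal directions of $\pt\Omega$, and put $\mathcal B=\sum c(\nu)c(\tau_a)\nabla_{\tau_a}$. For smooth $\phi$ the Lichnerowicz formula reads
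$$\int_\Omega\Big(|\nabla\phi|^2+\frac{\scal}4|\phi|^2\Big)=\int_\Omega|\cD\phi|^2+\int_{\pt\Omega}\la\mathcal B\phi,\phi\ra.$$
If $\chi\phi=\phi$, then $2\la\mathcal B\phi,\phi\ra=\la(\mathcal B\chi+\chi\mathcal B)\phi,\phi\ra$, and
$$\mathcal B\chi+\chi\mathcal B=\sum_ac(\nu)c(\tau_a)\nabla_{\tau_a}\chi=-H\chi+\sum_a\hat c(dN(\tau_a))c(\tau_a).$$
The last sum does not depend on the orthonormal basis, and a singular value decomposition shows that its operator norm is at most $\|dN\|$. The resulting inequality extends by density to $H^1$-sections satisfying the boundary condition.
\end{proof}

\subsection{Rounding the corners}

\begin{lm}
\label{round}
There are smooth Euclidean-convex domains $\Omega_k\subset P$ converging to $P$, smooth maps $N_k:\pt\Omega_k\to S^{n-1}$ of one and the same degree $\pm1$, and numbers $\eta_k\to0$ with the following properties.

(1) Each compact subset of the relative interior of $P_i$ lies in $\pt\Omega_k$ for large $k$, and $N_k=N_q(\xi_i)$ on it.

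(2) For all $u\in H^1(\Omega_k)$ we have $\int_{\pt\Omega_k}(\|dN_k\|-H)_+u^2\le\eta_k\|u\|^2_{H^1}$.
\end{lm}

\begin{proof}
Let $Z$ be the union of the faces of $P$ of codimension at least 3, and fix a small $\delta>0$.

\emph{Step 1: contracting the normals near $Z$.} For a face $F\subset Z$, the polytope $F^*$ contains its circumcenter and has circumradius less than $\pi/2$. For $t\in[0,1]$ let $c_{F,t}:F^*\to F^*$ be the radial map that multiplies the distance to the circumcenter by $t$. It is 1-Lipschitz, $c_{F,1}$ is the identity, and $c_{F,0}$ is constant.

Choose successively $\delta>s_0>r_0>s_1>\dots>s_{n-3}>r_{n-3}>0$ so that $\log(s_m/r_m)\ge1/\delta$ and
\begin{itemize}
\item[$(*)$] if $x$ is within $s_m$ of an $m$-face $F$ and of a face not containing $F$, then $x$ is within $r_l/2$ of an $l$-face for some $l<m$.
\end{itemize}
This is possible because a point sufficiently close to two faces is comparably close to their intersection. For an $m$-face $F\subset Z$ let $t_F(x)$ be $0$ if $\dist(x,F)\le r_m$, be $1$ if $\dist(x,F)\ge s_m$, and be affine in $\log\dist(x,F)$ in between.

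Let $x$ be within $r_{n-3}/2$ of a proper face $F_0$, and let $\xi\in F_0^*$. List the faces $F\subset Z$ with $t_F(x)<1$. If some $t_F(x)$ vanish, discard all faces whose dimension exceeds the least dimension of a face with $t_F(x)=0$. By $(*)$, the remaining faces are nested and lie in $F_0$. Apply the maps $c_{F,t_F(x)}$ to $\xi$, starting from the largest face, and call the result $\Xi(x,\xi)$. Again by $(*)$, near any given point this rule agrees with the composition along a fixed chain of faces. Therefore
\begin{itemize}
\item $\Xi$ is 1-Lipschitz in $\xi$, and is independent of $\xi$ for $x$ near $Z$;
\item $\Xi(x,\xi)=\xi$ if $\dist(x,Z)\ge\delta$;
\item $\Xi$ is locally Lipschitz in $x$, with $|d_x\Xi|\le\min(C_\delta,\,C\delta/\dist(x,Z))$.
\end{itemize}
Here $C$ does not depend on $\delta$.

\emph{Step 2: the domains.} Write $P=\bigcap\{\ell_i\le0\}$ with affine $\ell_i$. Let $\zeta\ge0$ be a smooth convex function that vanishes exactly on $(-\infty,-1]$ and has $\zeta(0)=1$. For $\e\ll r_{n-3}$ put
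$$\Omega=\Big\{\sum_i\zeta(\ell_i/\e)\le1\Big\}.$$
This is a smooth convex subset of $P$, and $\pt\Omega\setminus\pt P$ has area $O(\e)$. The principal curvatures of $\pt\Omega$ with respect to $g$ lie between $-C$ and $C/\e$. The lower bound holds because the Euclidean ones are non-negative and the Christoffel symbols of $g$ are bounded.

Call $i$ \emph{active} at $x\in\pt\Omega$ if $\ell_i(x)>-\e$. Outside the $C\e$-neighborhood of $Z$ there are two cases. If only $i$ is active, then $x\in P_i$, and we put $\xi(x)=\xi_i$. Otherwise exactly two indices $i,j$ are active, and $x$ is within $C\e$ of the ridge $P_i\cap P_j$. Then $\nu(x)$ lies on the arc between the unit gradients of $\ell_i$ and $\ell_j$, at some distance $\alpha(x)$ from the first. By domination this arc has length $\theta(x)\ge\theta_{ij}-C\e$. Let $\xi(x)$ be the point at distance $\theta_{ij}\alpha/\theta$ from $\xi_i$ on the arc $\xi_i\xi_j$. The curvature bounds give $|d\alpha|\le H+C\le C/\e$, and hence
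$$\theta_{ij}|d(\alpha/\theta)|\le(1+C\e)|d\alpha|+C\le H+C.$$

Put $N(x)=N_q(\Xi(x,\xi(x)))$. Near $Z$ no choice of $\xi(x)$ is needed, so this is a Lipschitz map on all of $\pt\Omega$. By Lemma~\ref{bus}(1) and the mean convexity of the facets, almost everywhere
$$\|dN\|-H\le C\delta/\dist(\cdot,Z)\ \text{ on }\pt\Omega\cap\pt P,\qquad\|dN\|-H\le C_\delta\ \text{ on }\pt\Omega\setminus\pt P.$$

\emph{Step 3: the estimate and the degree.} The domains $\Omega$ are uniformly Lipschitz, so their extension and trace constants are uniform. Extend $u$ to $\R^n$ and write $r=\dist(\cdot,Z)$. The trace inequality in $W^{1,1}$ and Hardy's inequality in codimension at least 3 give
$$\int_{\pt P}\frac{u^2}r\le C\int_P\Big(\frac{u^2}{r^2}+|\nabla u|^2\Big)\le C\|u\|^2_{H^1}.$$
The trace embedding $H^1\to L^{2(n-1)/(n-2)}$ gives $\int_{\pt\Omega\setminus\pt P}u^2\le C\e^{1/(n-1)}\|u\|^2_{H^1}$. So (2) holds with the constant $C\delta+C_\delta\e^{1/(n-1)}$.

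Let $\iota:P\to K$ be a homeomorphism respecting the faces. For each $x\in\pt\Omega$ the point $\Xi(x,\xi(x))$ lies in $F^*$ for some face $F$ within $\delta$ of $x$. By Lemma~\ref{bus}(1), if $\delta$ is small, then $N(x)$ is never opposite to the direction of $\log_q\iota(x)$. Hence $N$ has degree $\pm1$, with a sign determined by $\iota$.

Finally, mollify $N$. The mollifications converge uniformly and in $W^{1,n-1}$, so the degree is preserved and the constant in (2) changes arbitrarily little. It remains to let $\delta\to0$, taking $\e$ small enough for each $\delta$.
\end{proof}

\subsection{Solutions on the polytope}

Orient the identification $T_q\HH^n=\R^n$ so that the maps $N_k$ have degree one. From now on $N$ is the map on $\pt P$ that equals $N_q(\xi_i)$ on $P_i$.

\begin{lm}
\label{dirac}
For every bounded measurable $W:P\to T_q\HH^n$, problem~\eqref{bvp} on $P$ has a solution $\phi\in H^1$ with $\int_P|\phi|^2=1$ and
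$$\int_P\Big(|\nabla\phi|^2+\frac{\scal}4|\phi|^2\Big)\le\int_P|W|^2|\phi|^2.$$
\end{lm}

\begin{proof}
Take $L^2$-normalized solutions on $\Omega_k$ from Lemma~\ref{smooth}. By Lemma~\ref{round}(2) they are bounded in $H^1$, and the boundary terms have non-positive upper limit. Extend them to $P$ with bounded norms and take a subsequence converging weakly in $H^1$ and strongly in $L^2$. The boundary condition passes to the limit by Lemma~\ref{round}(1).
\end{proof}

We record what we need about $\phi$. Put $\rho=|\phi|^2$. Where $\rho>0$, put $\psi=\phi/|\phi|$ and $\omega=|\nabla\psi|$, and define a linear map $R:T_xP\to T_q\HH^n$ by
$$\la Rv,w\ra=\la\hat c(w)c(v)\psi,\psi\ra.$$
Its operator norm is at most 1. Since $|\nabla\phi|^2=|\nabla\sqrt\rho|^2+\rho\omega^2$, we have
\begin{equation}
\label{D1}
\int_P\Big(|\nabla\sqrt\rho|^2+\rho\omega^2+\frac{\scal}4\rho\Big)\le\int_P\rho|W|^2.
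\end{equation}
For constant $w$ we compute $\dv(\rho R^Tw)=2\la\hat c(w)\cD\phi,\phi\ra=-2\rho\la W,w\ra$. The boundary condition says that $\la R\nu,N\ra=1$ where $\rho>0$. Thus
\begin{equation}
\label{D2}
\dv(\rho R)=-2\rho W\ \text{ in }P,\qquad\rho R\nu=\rho N,\quad\rho R^TN=\rho\nu\ \text{ on }\pt P.
\end{equation}
The equation can also be written as $c(\nabla\log\sqrt\rho)\psi+\hat c(W)\psi=-\cD\psi$. Pairing it with $c(v)\psi$ and with $\hat c(w)\psi$, we see that $\nabla\log\sqrt\rho+R^TW$ and $R\nabla\log\sqrt\rho+W$ are bounded by $|\cD\psi|$. Hence
\begin{equation}
\label{D3}
|\nabla R|+|\nabla\log\rho+2R^TW|+|W-RR^TW|\le C_n\,\omega.
\end{equation}
Below, $R$ is differentiated only within expressions that are locally Lipschitz functions of $\phi$, such as $\rho R$. So the zero set of $\phi$ causes no difficulty.

\section{Almost minimizing maps}

\subsection{Contraction towards a point}

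The energy~\eqref{energy} is continuous and bounded below on the complete metric space $W^{1,1}(P;K)$. Apply Theorem~\ref{ekeland} with $\e_j\to0$ to obtain maps $f_j$. They are bounded in $W^{1,1}$, so we may assume that they converge in $L^1$ to a map $f:P\to K$ of bounded variation. These choices do not depend on $q$.

Fix $q\in\inter K$. Constants $C$ may depend on $P$, $g$, $K$ and $q$. Consider the Poincar\'e coordinate
$$U:\HH^n\to T_q\HH^n,\qquad U(\exp_q(rw))=2\tanh(r/2)\,w\quad\text{for }|w|=1.$$
It is conformal with factor $\sech^2(r/2)$. Put $V=U\circ f_j$. Write a singular value decomposition as $dV(e_a)=\mu_av_a$, where $\mu_a\ge0$ and $(e_a)$, $(v_a)$ are orthonormal bases. Define
$$M=\sum_a\mu_a\,v_a\otimes v_a,\qquad G=\sum_a\mu_a|V\wedge v_a|^2=|V|^2\tr M-\la MV,V\ra.$$

\begin{lm}
\label{var}
For large $j$ and every non-negative $\rho\in W^{1,1}(P)$ we have $\int_P\rho\|dV\|\le C\|\rho\|_{W^{1,1}}$ and
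$$\int_P\rho\Big(\|dV\|+\frac G2\Big)+\int_{\pt P}\rho\big(\kappa|V\wedge N|^2-\la V,N\ra\big)\le\int_P|V||\nabla\rho|+C\e_j\|\rho\|_{W^{1,1}}.$$
\end{lm}

\begin{proof}
By truncation we may assume that $\rho$ is bounded. Let $r=\dist(q,\cdot)$ and $Y=2\tanh(r/2)\nabla r$. The flow $\varphi_t$ of $-Y$ maps $K$ into itself for $t\ge0$. The tensor $\nabla Y$ has the eigenvalue $1-\tanh^2(r/2)$ in the radial direction and $1+\tanh^2(r/2)$ in the other directions. So for a unit vector $e$,
$$\la\nabla_eY,e\ra=\sech^2(r/2)+\tfrac12|Y\wedge e|^2.$$

Since $U$ is conformal, $df_j(e_a)=\lambda_ae_a'$ with $(e'_a)$ orthonormal, $\mu_a=\sech^2(r/2)\lambda_a\le\lambda_a$, and $|Y\wedge e_a'|=|V\wedge v_a|$. For $u_t(x)=\varphi_{t\rho(x)}(f_j(x))$ the triangle inequality for the trace norm gives
$$\|du_t\|\le\sum_a\lambda_a|d\varphi_{t\rho}(e_a')|+t|V||\nabla\rho|\le(1+O(t^2))\|df_j\|-t\rho\Big(\|dV\|+\frac G2\Big)+t|V||\nabla\rho|.$$
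On $P_i$, the convexity of $b_i$, Lemma~\ref{bus}(2) and the inequality $|V|\le r$ give
$$-\frac d{dt}\Big|_{t=0+}b_i(u_t)\ge\rho|V|\,\frac{b_i(f_j)-b_i(q)}r\ge\rho\big(\kappa|V\wedge N|^2-\la V,N\ra\big).$$
Also $\|u_t-f_j\|_{W^{1,1}}\le Ct(\|\rho\|_{W^{1,1}}+\int\rho\|dV\|)$ for small $t$. By the choice of $f_j$ we get the second inequality with an additional term $C\e_j\int\rho\|dV\|$ on the right. For large $j$ this implies the first inequality, which then absorbs the additional term.
\end{proof}

\subsection{The main estimate}

Let $h>0$ be small and let $j$ be so large that $\e_j\le h^5$. Take $\rho$, $R$, $\omega$ from Section~\ref{diracsec} for the potential $W=h^{-2}V$. Put
$$D=\|dV\|-\la dV,R\ra=\sum_a\mu_a(1-\la Re_a,v_a\ra).$$
Since $R$ has operator norm at most 1,
\begin{equation}
\label{defect}
\sum_a\mu_a|Re_a-v_a|^2\le2D,\qquad\sum_a\mu_a|R^Tv_a-e_a|^2\le2D.
\end{equation}

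\begin{lm}
\label{key}
We have $\int_P\rho\|dV\|\le Ch^{-2}$ and
$$\int_P\rho\Big(h^2\omega^2+D+\frac G2\Big)+\kappa\int_{\pt P}\rho|V\wedge N|^2\le-\frac{h^2}4\int_P\rho\scal+Ch^3.$$
\end{lm}

\begin{proof}
As $|V|\le2$, inequality~\eqref{D1} gives $\|\rho\|_{W^{1,1}}\le Ch^{-2}$. The first claim follows from Lemma~\ref{var}. In particular $\rho R^TV\in W^{1,1}$, and~\eqref{D2} yields
$$\int_P\rho\la dV,R\ra=2h^{-2}\int_P\rho|V|^2+\int_{\pt P}\rho\la V,N\ra.$$
Next, $|V||\nabla\rho|\le h^2|\nabla\sqrt\rho|^2+h^{-2}\rho|V|^2$. So by~\eqref{D1}
$$\int_P|V||\nabla\rho|\le2h^{-2}\int_P\rho|V|^2-h^2\int_P\rho\Big(\omega^2+\frac{\scal}4\Big).$$
Substitute these two formulas into Lemma~\ref{var}.
\end{proof}

\section{Concentration of the solutions}

\subsection{Good points}
\label{goodsec}

Choose countably many disjoint compact sets $E_l\subset\inter P$ such that $f$ is bi-Lipschitz on $E_l$, is $L^1$-differentiable with invertible differential at every point of $E_l$, and has degenerate differential almost everywhere outside $E=\bigcup E_l$.

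For $x\in P_i$ let $\gamma_{j,x}$ be the length measure on the intersection of $K$ with the ray from $f_j(x)$ to $\xi_i$. The measures
$$m_j=(f_j)_*\big(\|df_j\|\vol_g\big)+\int_{\pt P}\gamma_{j,x}\,dx$$
on $K$ have bounded mass. Passing to a subsequence, we assume that they converge weakly to a measure $m$.

\begin{dfn}
A point $q\in\inter K$ is \emph{good} if

(1) there is $C$ such that $m(B(q,r))\le Cr^n$ for all $r>0$;

(2) for every $\eta>0$ there are a finite set $\Gamma\subset E\cap f^{-1}(q)$ and a number $L$ such that for all small $r$ the set $f^{-1}(B(q,r))$ lies in the $Lr$-neighborhood of $\Gamma$, up to a set of volume at most $\eta r^n$.
\end{dfn}

\begin{lm}
\label{good}
Almost every point of $K$ is good.
\end{lm}

\begin{proof}
Condition (1) holds almost everywhere by the differentiation of measures. Let $\beta_l$ be the push-forward by $f$ of the volume on $P\setminus(E_1\cup\dots\cup E_l)$. By the area formula, the push-forward of the volume on $P\setminus E$ is singular. So the masses of the absolutely continuous parts of the decreasing measures $\beta_l$ tend to zero. Hence at almost every $q$ the densities of all $\beta_l$ exist and tend to zero. For such $q$, condition (2) holds with $\Gamma=f^{-1}(q)\cap(E_1\cup\dots\cup E_l)$ for large $l$, because each of these sets is compact and $f$ is bi-Lipschitz on it.
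\end{proof}

Fix a good point $q$. For each small $h$ choose $j=j(h)$ so large that
\begin{equation}
\label{choice}
\e_j\le h^5,\qquad\|f_j-f\|_{L^1}\le h^{n+2},\qquad m_j(B(q,r))\le Cr^n\ \text{ for all }r\ge h.
\end{equation}
The last condition needs to be checked only for finitely many dyadic radii.

\emph{For the rest of this section we rescale.} We give $P$ the metric $h^{-2}g$, replace $V$ by $V/h$, and renormalize $\rho$ to have integral 1. The quantities $\omega$, $M$, $G$, $D$ now refer to the new data, while $\scal$ still denotes the scalar curvature of $g$. Then~\eqref{D2} and~\eqref{D3} hold with $W=V$, we have $|V|\le2/h$, and Lemma~\ref{key} becomes
\begin{gather}
\label{small}
\int_P\rho(\omega^2+D)\le Ch^2,\qquad\int_{\pt P}\rho|V\wedge N|^2\le Ch,\qquad\int_P\rho\|dV\|\le Ch^{-2},\\
\label{gain}
\int_P\rho G\le-\frac12\int_P\rho\scal+Ch\le C.
\end{gather}
The trace and Sobolev constants of $W^{1,1}(P)$ remain bounded as $h\to0$.

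\subsection{The scale of concentration}
\label{scalesec}

\begin{lm}
\label{tight}
There is $C$ such that for all small $h$ and all $T\ge1$
$$\int_P\Big(\rho|V|+|\nabla\rho|+\frac{\rho\|dV\|}{(1+|V|)^2}\Big)\le C,\qquad\int_{\{\rho\ge T\}}\rho(1+|V|)\le CT^{-\frac1{n-1}}+Ch.$$
\end{lm}

\begin{proof}
Put $\Lambda=1+\int_P\rho|V|\le C/h$. By~\eqref{D3} and the trace inequality,
\begin{equation}
\label{t0}
\int_P|\nabla\rho|+\int_{\pt P}\rho\le C\Lambda.
\end{equation}
If $S$ is symmetric and $0\le S\le I$, then $|\la Sv_a,Re_a-v_a\ra|\le\frac12\la Sv_a,v_a\ra+\frac12|Re_a-v_a|^2$. With~\eqref{defect} this gives
\begin{equation}
\label{t1}
\tfrac12\tr(SM)-D\le\la S\,dV,R\ra\le\tfrac32\tr(SM)+D.
\end{equation}

\emph{Step 1: a weighted bound on $dV$.} Take $\Psi=V/(1+|V|)$. Then $d\Psi=S\,dV$ with $(1+|V|)^{-2}I\le S\le I$. By~\eqref{D2} and~\eqref{t0},
$$\int_P\rho\la d\Psi,R\ra=2\int_P\rho\la V,\Psi\ra+\int_{\pt P}\rho\la\Psi,N\ra\le C\Lambda.$$
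So~\eqref{t1} implies
\begin{equation}
\label{t2}
\int_P\frac{\rho\|dV\|}{(1+|V|)^2}\le C\Lambda.
\end{equation}

\emph{Step 2: the region where $\rho$ is small.} Put $\rho_T=\min(\rho,T)$. By~\eqref{D2} and~\eqref{D3},
$$\dv(\rho_TR)=-2\rho V\mathbf 1_{\{\rho<T\}}+O(\rho\omega).$$
Now take $\Psi=V/\max(1,|V|)$. Then $\la V,\Psi\ra\ge|V|-1$, and $d\Psi=S\,dV$ with $0\le S\le I$ and $\tr(SM)\le\|dV\|\mathbf 1_{\{|V|\le1\}}+G$. Integrating by parts and using~\eqref{small}, \eqref{gain} and~\eqref{t1}, we get
$$\int_{\{\rho<T\}}\rho|V|\le C+T\int_{\{|V|\le1\}}\|dV\|+\int_{\pt P\cap\{\la V,N\ra<0\}}\rho_T.$$
The first integral on the right is at most $h^{-n}m_j(B(q,2h))\le C$. In the second, the part where $|V\wedge N|>1$ contributes at most $Ch$ by~\eqref{small}.

At a point $x$ of the remaining part, Lemma~\ref{bus}(3) shows that the ray defining $\gamma_{j,x}$ passes within $C_0h$ of $q$, where $C_0$ depends only on $K$. So the ray has length at least $h$ inside $B(q,(C_0+1)h)$. By~\eqref{choice}, this part of $\pt P$ has $g$-area at most $Ch^{n-1}$, hence bounded rescaled area. Therefore
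\begin{equation}
\label{t3}
\int_{\{\rho<T\}}\rho|V|\le CT.
\end{equation}

\emph{Step 3: a tensor with small divergence.} Put $X=R^TV$ and
$$\Theta=\rho\,\Theta_0(X),\qquad\Theta_0(X)=\frac{|X|^2I-X\otimes X}{\sqrt{1+|X|^2}}.$$
This tensor is positive semidefinite and belongs to $W^{1,1}$. The map $\Theta_0$ has bounded derivative, $|\Theta_0(X)|\le C|X|$, and $\Theta_0(X)X=0$. For a unit vector $e$, direct differentiation gives
$$(\pt_e\Theta_0)e=\frac{\la X,e\ra e-X}{(1+|X|^2)^{1/2}}-\frac{\la X,e\ra(|X|^2e-\la X,e\ra X)}{(1+|X|^2)^{3/2}},\qquad|(\pt_e\Theta_0)e|\le\frac{2|X\wedge e|}{\sqrt{1+|X|^2}}.$$

Put $\delta_a=|R^Tv_a-e_a|$ and $s_a=|V\wedge v_a|+\delta_a|V|$. Then $|X-\la V,v_a\ra e_a|\le s_a$. So $|X\wedge e_a|\le s_a$ and $|X|\ge|V|-2s_a$. Considering separately the cases $s_a\le(1+|V|)/4$ and $s_a>(1+|V|)/4$, we obtain
$$\frac{|X\wedge e_a|}{\sqrt{1+|X|^2}}\le\frac{Cs_a}{1+|V|}.$$
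By~\eqref{D3}, $\nabla\rho=-2\rho X+O(\rho\omega)$ and $\nabla_{e_a}X=\mu_ae_a+O(\mu_a\delta_a+\omega|V|)$. Consequently,
$$|\dv\Theta|\le C\rho\Big(\omega|V|+\sum_a\mu_a\delta_a+\sum_a\frac{\mu_a|V\wedge v_a|}{1+|V|}\Big)\le C\rho\Big(\omega|V|+\sqrt{D\|dV\|}+\frac{\sqrt{G\|dV\|}}{1+|V|}\Big).$$
By the Cauchy--Schwarz inequality, \eqref{small} and $|V|\le2/h$, the first two terms have bounded integrals. By~\eqref{gain} and~\eqref{t2}, the integral of the third is at most $C\sqrt\Lambda$. On the boundary, \eqref{D2} gives $|\Theta\nu|\le\rho|X\wedge\nu|\le\rho|V\wedge N|$. Using~\eqref{small} and~\eqref{t0} we conclude that
\begin{equation}
\label{t4}
\int_P|\dv\Theta|+\int_{\pt P}|\Theta\nu|\le C\sqrt\Lambda.
\end{equation}

\emph{Step 4: the region where $\rho$ is large.} Use the coordinates $x/h$ on $P$. In them the rescaled metric is uniformly comparable to the Euclidean one and has Christoffel symbols $O(h)$. Let $A^{ab}=\Theta^{ab}+\Lambda^{-1/2}\rho\,\delta^{ab}$, extended by zero outside $P$. By~\eqref{t0}, \eqref{t4} and $h\Lambda\le C$, its Euclidean divergence has mass at most $C\sqrt\Lambda$. The tensor $\Theta_0(X)$ has $n-1$ eigenvalues equal to $|X|^2/\sqrt{1+|X|^2}\ge(|X|-1)_+$. So Theorem~\ref{serre} gives
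$$\int_P\rho^{\frac n{n-1}}(|X|-1)_+\le C\Lambda^{\frac1{2(n-1)}}\Lambda^{\frac n{2(n-1)}}\le C\Lambda,$$
where we used $n\ge3$. By~\eqref{D3} we have $|V|\le|X|+C\omega$. Hence
\begin{equation}
\label{t5}
\int_{\{\rho\ge T\}}\rho|V|\le\int_{\{\rho\ge T\}}\rho+Ch+CT^{-\frac1{n-1}}\Lambda.
\end{equation}

Adding~\eqref{t3} and~\eqref{t5} for a large fixed $T$, we get $\Lambda\le C$. With~\eqref{t0} and~\eqref{t2} this proves the first claim. The Sobolev inequality now gives $\int\rho^{n/(n-1)}\le C$, and the second claim follows from~\eqref{t5}.
\end{proof}

\subsection{The Gaussian limit}

Let $x$ belong to the countable set $E\cap f^{-1}(q)$, and put $A=df_x$. Use normal coordinates $z$ of the rescaled metric centered at $x$. As $h\to0$, their domains exhaust $\R^n$ and the metric converges locally smoothly to the Euclidean one. By $L^1$-differentiability and~\eqref{choice}, $V\to Az$ in $L^1_{loc}$.

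By Lemma~\ref{tight} and~\eqref{D3}, $\rho$ and $\rho R$ are bounded in $W^{1,1}$. Choose a sequence $h\to0$ along which, for every such $x$, they converge in $L^1_{loc}$ to limits $\rho_x$ and $\rho_xR_x$. Put $p_x=\int_{\R^n}\rho_x$.

\begin{lm}
\label{mass}
We have $\sum_xp_x=1$.
\end{lm}

\begin{proof}
The sum is at most 1, since the rescaled distances between distinct points tend to infinity. By Lemma~\ref{tight}, the set $\{|V|>a\}$ has $\rho$-mass at most $C/a$, and any set of volume $\eta$ has $\rho$-mass at most $C\eta^{1/n}$. Since $q$ is good and~\eqref{choice} holds, for all $a$ and $\eta$ the set $\{|V|\le a\}$ stays at bounded distance from a finite subset of $E\cap f^{-1}(q)$, up to a set of volume $\eta$. So the sum is at least $1-C/a-C\eta^{1/n}$.
\end{proof}

\begin{lm}
\label{gauss}
If $p_x>0$, then $R_x$ is the constant orthogonal map in the polar decomposition $A=R_x\sqrt{A^TA}$, and $\rho_x$ is a multiple of $\exp(-\la\sqrt{A^TA}\,z,z\ra)$.
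\end{lm}

\begin{proof}
By the second claim of Lemma~\ref{tight}, $\rho V\to\rho_xAz$ and $\rho R^TV\to\rho_xR_x^TAz$ in $L^1_{loc}$. Since $\int\rho\omega\to0$, from~\eqref{D3} we get
$$\nabla\rho_x=-2\rho_xR_x^TAz,\qquad\nabla(\rho_xR_x)=R_x\otimes\nabla\rho_x,\qquad\rho_xAz=\rho_xR_xR_x^TAz.$$
The first equation bounds $|\nabla\log(\rho_x+t)|$ by $2|Az|$ for all $t>0$. So $\rho_x$ is positive and locally Lipschitz. The second then shows that $R_x$ is constant, and the third that it is orthogonal. Thus $\log\rho_x$ has the constant Hessian $-2R_x^TA$. This matrix is symmetric, and it is negative definite because $\rho_x$ is integrable.
\end{proof}

\begin{lm}
\label{lower}
We have $\displaystyle\lim_{L\to\infty}\liminf_{h\to0}\int_{\{|z|\le L\}}\rho G\ge p_x\,\sigma_2(A)$.
\end{lm}

\begin{proof}
We may assume that $p_x>0$. Fix $\zeta\in C_c^\infty(\R^n)$ with $0\le\zeta\le1$, and $0<\eta<1$. Take a logarithmic cutoff $\chi:\R^n\to[0,1]$ that equals 1 near 0, is supported in $B(0,\eta)$, and satisfies $|w||\nabla\chi(w)|\le\eta$. Put
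$$S=|Az|^2I-Az\otimes Az,\qquad w=V-Az,\qquad\Psi=\zeta\chi(w)Sw.$$
Then $\Psi=O(\eta)$, where implied constants may depend on $\zeta$ and $A$. On the set $\{z\in\operatorname{supp}\zeta:|w|\le\eta\}$ the map $V$ is bounded, so $\rho\|dV\|$ has bounded integral there by Lemma~\ref{tight}. On this set
$$d\Psi=\zeta\chi S(dV-A)+O(\eta)(1+\|dV\|),$$
and elsewhere $d\Psi=0$. By~\eqref{D2}, $\int\rho\la d\Psi,R\ra=2\int\rho\la V,\Psi\ra=O(\eta)$. Since $\chi(w)\to1$ locally in measure, we get
$$\int\zeta\chi\rho\la S\,dV,R\ra=\int\zeta\rho_x\tr(SAR_x^T)+O(\eta)+o(1).$$
On the same set, \eqref{defect} gives
$$\la S\,dV,R\ra\le\tr(SM)+C\sqrt{D\|dV\|}\le G+C\eta\|dV\|+C\sqrt{D\|dV\|}.$$
Let $h\to0$, then $\eta\to0$, and then let $\zeta$ increase to 1. The limit in the statement is at least $\int\rho_x\tr(SAR_x^T)$.

Choose orthonormal bases in which $R_x=I$ and $A=\operatorname{diag}(\lambda_a)$. By Lemma~\ref{gauss}, $\int\rho_xz_b^2=p_x/(2\lambda_b)$. Therefore
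$$\int\rho_x\tr(SA)=\sum_{a\ne b}\lambda_a\lambda_b^2\int\rho_xz_b^2=p_x\sum_{a<b}\lambda_a\lambda_b.$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cover}]
Let $q$ be good. By Lemma~\ref{mass}, $\int\rho\scal\to\sum p_x\scal(x)$. As $G\ge0$, Lemma~\ref{lower} and~\eqref{gain} give
$$\sum_xp_x\Big(\sigma_2(df_x)+\frac12\scal(x)\Big)\le0.$$
Since $\sum p_x=1$, some $x\in E\cap f^{-1}(q)$ has $\sigma_2(df_x)\le-\frac12\scal(x)$. By Lemma~\ref{good} this applies to almost every $q$.
\end{proof}

\section{Proofs of the main results}

\subsection{The volume inequality}

Let $E'$ be the set of $x\in E$ with $\sigma_2(df_x)\le-\frac12\scal(x)$. We have shown that $f(E')$ has full measure in $K$. Apply the area formula on each $E_l$, and then the arithmetic-geometric mean inequality to the products $\lambda_a\lambda_b$ of singular values. This gives
\begin{equation}
\label{chain}
\vol(K)\le\int_{E'}|\det df|\le\int_{E'}\left(\frac{2\sigma_2(df)}{n(n-1)}\right)^{n/2}\le\int_P\left(\frac{\scal_-}{n(n-1)}\right)^{n/2},
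\end{equation}
which proves~\eqref{mainineq}.

\subsection{The case of equality}

Assume that $\scal\ge-n(n-1)$ and $\vol(P,g)=\vol(K)$. By~\eqref{chain}, $E'$ has full measure and $\lambda_a\lambda_b=1$ almost everywhere for all $a\ne b$. Since $n\ge3$, the differential $df_x$ is a linear isometry for almost every $x$. We first have to exclude a singular part in the derivative of $f$.

\begin{lm}
\label{mollify}
There is a minimizing sequence $u_k$ for $\cE$ such that $u_k\to f$ and $du_k\to df$ almost everywhere.
\end{lm}

\begin{proof}
By density, replace $f_j$ by a minimizing sequence of smooth maps with the same limit. Let $\zeta=\prod(-\ell_i)$. For small $\delta$ and $|z|\le1$, the map $\tau_z(x)=x+\delta\zeta(x)z$ is a diffeomorphism of $P$ that fixes $\pt P$ and is $C\delta$-close to the identity in $C^1$. Let $\beta$ be a smooth radial probability density supported in the unit ball. Define $f_{j,\delta}(x)\in K$ as the barycenter of the points $f_j(\tau_zx)$, that is, the solution $y$ of
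$$\int\log_y\big(f_j(\tau_zx)\big)\beta(z)\,dz=0.$$
Define $f_\delta$ in the same way from $f$.

In $\HH^n$ the Hessian of $\frac12\dist^2(\cdot,p)$ is at least the identity, and $\log_y$ is 1-Lipschitz. Differentiating the equation, we get
$$\|df_{j,\delta}\|\le\int\|d(f_j\circ\tau_z)\|\beta(z)\,dz.$$
The boundary values are unchanged, so $\cE(f_{j,\delta})\le\cE(f_j)+C\delta$.

In the interior of $P$, the substitution $x'=\tau_zx$ moves the dependence on $x$ to a smooth kernel of width $\delta\zeta(x)$. This shows that $f_{j,\delta}\to f_\delta$ in $C^1_{loc}$ as $j\to\infty$. It also shows that $(f_\delta,df_\delta)\to(f,df)$ as $\delta\to0$ at every point of $L^1$-differentiability, since the derivative of the kernel is $O(\delta^{-n-1})$. Take a diagonal sequence.
\end{proof}

\begin{lm}
\label{lip}
The map $f$ has a Lipschitz representative, and it minimizes $\cE$.
\end{lm}

\begin{proof}
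Let $\tau_t$ be the flow of a smooth vector field compactly supported in $\inter P$, and put $u_\pm=u_k\circ\tau_{\pm t}$. If $\lambda_a$ and $e_a$ are the singular values and directions of $du_k$ at $x$, then a change of variables gives
$$\int_P\|d(u_k\circ\tau_t)\|\le\int_P\sum_a\lambda_a\,\big|(d\tau_t)_{\tau_{-t}x}^Te_a\big|\,\det(d\tau_{-t})_x.$$
Equality holds at $t=0$, and the right-hand side has second derivative in $t$ bounded uniformly in $k$. Hence $\cE(u_+)+\cE(u_-)\le2\cE(u_k)+Ct^2$.

Let $u(x)$ be the midpoint of $u_+(x)$ and $u_-(x)$, and let $s(x)$ be their distance. Identify tangent spaces by parallel transport along the segment between them. The Jacobi equation gives $du=\frac12Q(du_++du_-)$, where $Q$ is the identity along the segment and $\sech(s/2)$ times the identity orthogonally to it. All these maps have the same boundary values, and $\cE(u)\ge\inf\cE$. Therefore
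$$\limsup_{k\to\infty}\int_P\sum_\pm\big(\|du_\pm\|-\|Q\,du_\pm\|\big)\le Ct^2.$$
The integrand is non-negative. The limits of $du_\pm$ are $df\circ d\tau_{\pm t}$, whose singular values lie in $[1/2,2]$ for small $t$. For a map $B=\sum\lambda_ae_a'\otimes e_a$ with such singular values,
$$\|B\|-\|QB\|\ge\sum_a\lambda_a(1-|Qe_a'|)\ge\frac14\sum_a(1-|Qe'_a|^2)=\frac{n-1}4\tanh^2\frac s2.$$
Since $K$ is bounded, Fatou's lemma gives $\int_P\dist(f\circ\tau_t,f\circ\tau_{-t})^2\le Ct^2$. Thus $f\in H^1_{loc}(\inter P)$. Its differential is bounded and $P$ is convex, so $f$ is Lipschitz on $P$.

It remains to check that $\cE(f)\le\liminf\cE(u_k)$. Take compact subsets of the relative interiors of the facets that cover all of $\pt P$ except area $\eta$. Take disjoint normal collars of small width $s$ over them, with coordinates $(x,t)$. As $b_i$ is 1-Lipschitz,
$$b_i(u_k(x,0))+\int_0^s\|du_k(x,t)\|\,dt\ge b_i(u_k(x,s)).$$
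For almost every $s$ the right-hand side converges to $b_i(f(x,s))$ for almost every $x$. Using Fatou's lemma outside the collars, we get $\liminf\cE(u_k)\ge\cE(f)-C(\eta+s)$. Let $s\to0$ and then $\eta\to0$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{main1}]
The nearest-point projection to $K$ is 1-Lipschitz. So $f$ minimizes $\int\|df\|$ among Lipschitz maps to $\HH^n$ with the same boundary values. At a linear isometry the functions $\|A\|$ and $\frac12|A|^2$ have the same derivative. Hence $f$ is a Lipschitz weakly harmonic map, and is smooth in $\inter P$. It is therefore a local isometry from $\inter P$ to $\inter K$. Since $\nabla df=0$, it is smooth up to the boundary.

Let $x$ be in the relative interior of $P_i$, and put $y=f(x)$ and $\nu'=df_x(\nu)$. Apply to $f$ the variation from the proof of Lemma~\ref{var}, with smooth $\rho\ge0$ supported near $x$. By harmonicity, the first variation of $\int\|df\|$ is $-\int_{\pt P}\rho\la Y,df(\nu)\ra$. As $\rho$ is arbitrary, the minimality of $f$ and the convexity of $b_i$ give
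$$b_i(q)\ge b_i(y)-\la\nu',\log_yq\ra\qquad\text{for all }q\in\inter K.$$
Take $q=\exp_y(-s\nu')$ with small $s>0$, which lies in $f(\inter P)$. Then $b_i(q)\ge b_i(y)+s$. By~\eqref{grad}, the ray from $q$ to $\xi_i$ arrives at $y$ with direction $\nu'$.

Suppose that $y\in\inter K$. Then $df(\nu)=-\nabla b_i$ on $P_i$ near $x$, so $b_i\circ f$ is constant there. By Lemma~\ref{bus}(2) at the point $y$, the vectors $v=\log_yf(x')$ with $x'\in P_i$ near $x$ satisfy $\la v,\nu'\ra\ge\kappa|v\wedge\nu'|^2$. So all principal curvatures of $P_i$ at $x$ are negative, which contradicts $H\ge0$.

Thus $f(\pt P)\subset\pt K$. The local isometry $\inter P\to\inter K$ is then proper, so it is a covering and hence an isometry. It extends to an isometry $P\to K$, which takes each $P_i$ into some facet $K_l$. Choose $x$ so that $y$ is in the relative interior of $K_l$. The ray to $\xi_i$ found above meets $K_l$ orthogonally at $y$, so it continues in $K_l+C_{K_l}$ as $y+t\xi_l$. By Lemma~\ref{cat}, $l=i$.
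\end{proof}

\subsection{Stoker's conjecture}

\begin{proof}[Proof of Theorem~\ref{main2}]
Regard $K'$ as a Riemannian polytope by the Klein model. It has scalar curvature $-n(n-1)$ and totally geodesic facets. If its angles are at most those of $K$, then it dominates $K$. By Theorem~\ref{main1}, either $\vol(K')>\vol(K)$, or there is an isometry $K'\to K$ respecting the facets. Such an isometry extends to $\HH^n$.

If the angles are equal, then $K$ also dominates $K'$. So the volumes are equal and the second alternative holds.
\end{proof}

\end{document}
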